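# THE RANK OF THE GROUP OF ALGEBRAIC CLASSES ON A COMPACT SHIMURA VARIETY

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

How much of the cohomology of a Shimura variety is algebraic? The Betti and Hodge numbers of congruence covers are governed by the limit multiplicity formula of DeGeorge and Wallach [DW]. In the middle degree they grow in proportion to the volume, and in the other degrees more slowly. There is no such formula for the span of the algebraic cycles. In the middle degree, algebraic and transcendental classes can belong to the same representation of the real group, so analysis at the infinite place does not separate them.

Let $(G,X)$ be a Shimura datum of Hodge type with reflex field $E$ and $d=\dim X\ge1$, and assume that $G^{\rm ad}$ is anisotropic over $\mathbf Q$. Fix a neat compact open subgroup $K=\prod K_v$ of $G(\mathbf A_f)$, a model $\mathcal G$ of $G$ over $\mathbf Z$, and a prime $\ell$. Let $\Sigma\ni\ell$ be a sufficiently large finite set of primes. For $N$ prime to $\Sigma$, let $K(N)$ be the kernel of $K\to\mathcal G(\mathbf Z/N)$. The Shimura variety $S_N$ of level $K(N)$ is smooth and projective over $E$, and covers $S_1$ with degree
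$$V=|\mathcal G(\mathbf Z/N)|.$$
Let $\rho_k(N)$ be the dimension of the span of the algebraic cycles in $H^{2k}(S_N(\mathbf C),\mathbf Q)$. Hecke correspondences on the square of a Shimura curve show that it can grow like a power of $V$. Hodge theory gives
$$\rho_k(N)\le h^{k,k}(S_N)\ll V, \tag{1}$$
and when $d=2k$ the Hodge number has exact order $V$.

More is known where the Tate classes have been classified in automorphic terms. This was done for Hilbert modular surfaces in [HLR, MR] and for Picard modular surfaces in [BR]; see [GH] for Hilbert modular varieties. The results of [BMM] on ball quotients concern degrees away from the middle. For cycles defined over one fixed number field, the congruence relation and equidistribution of Hecke eigenvalues at a single prime, as in [Se], give $o(V)$. The field of definition of the cycles grows with $N$, however, and we know of no published improvement of (1) in the middle degree for general $G$. We obtain a power saving.

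**Theorem 1.** *There is $\delta>0$, depending only on $(G,X)$, such that for all $k$ and all $N$ prime to $\Sigma$*
$$\rho_k(N)\ll VN^{-\delta}.$$
*The same bound holds for the dimension of the space of Tate classes, that is, of classes in $H^{2k}(S_{N,\overline{\mathbf Q}},\overline{\mathbf Q}_\ell(k))$ fixed by some open subgroup of ${\rm Gal}(\overline{\mathbf Q}/E)$.*

Throughout, implied constants may depend on $G,X,K$ and $\ell$.

The proof shows that a Tate class forces polynomial relations among Satake parameters at many small primes. These relations serve as an amplifier in a mean value inequality. That technique is due to Duke [Du], who used it to count forms of weight one; see also [MV]. Here the relations involve an unknown Galois character, and there are too many characters to treat one at a time. But the character is almost determined by the Bernstein components at the primes dividing $N$. We therefore prove a mean value inequality in which the amplifier may vary with these components.

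Theorem 1 can be restated for connected varieties, such as the compact ball quotients contained in unitary Shimura varieties.

**Corollary.** *There is $\delta'>0$ such that on every connected component $Y$ of $S_N(\mathbf C)$ the algebraic cycles span a space of dimension $O({\rm vol}(Y)^{1-\delta'})$.*

The method bounds a larger part of the cohomology. Call an irreducible Galois representation *potentially abelian* if some open subgroup has abelian image.

**Theorem 2.** *For some $\delta>0$ depending only on $(G,X)$, the potentially abelian Jordan–Hölder constituents of $H^*(S_{N,\overline{\mathbf Q}},\overline{\mathbf Q}_\ell)$, counted with multiplicity, have total dimension $O(VN^{-\delta})$.*

Thus all motives with complex multiplication, taken together, fill a proportion $O(N^{-\delta})$ of the cohomology.

Two recent theorems are used, and both are stated in §4. One is the local-global compatibility of Daniels, van Hoften, Kim and Zhang [DHKZ]. The other is the zero-free half-plane for Dedekind zeta functions [CT, Li], which extends [OAI]. The latter is needed only for constituents of dimension greater than one. In particular, the bound for cycles defined over abelian extensions of $E$ does not depend on it.

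## 2. Approximate orthogonality of Hecke eigenvalues

Pull-back to a finite cover is injective on cohomology, so we may shrink $K$. We take $G\subset{\rm GSp}_{2g}$, with $\mathcal G$ its closure over $\mathbf Z$, and $K\subset{\rm GSp}_{2g}(\widehat{\mathbf Z})$ trivial modulo $15$. The set $\Sigma$ contains $2,3,5$ and will be enlarged finitely many times, independently of $N$.

For $v\notin\Sigma$ we may assume that $\mathcal G$ is reductive over $\mathbf Z_v$ and that $K_v=\mathcal G(\mathbf Z_v)$. Write $K_v(n)$ for the kernel of reduction modulo $v^n$. Write $G(\mathbf Q_v)^1$ for the subgroup on which all $\mathbf Q_v$-rational characters have absolute value $1$. Haar measures give each $K_v$ volume $1$.

The quotient $[G]=G(\mathbf Q)\mathbf R_{>0}\backslash G(\mathbf A)$ is compact. Let $\Pi$ be the family of irreducible summands $\pi$ of $L^2([G])$, repeated with multiplicity, such that $\pi_f^{K(N)}\ne0$ and $\pi_\infty$ has cohomology with trivial coefficients. Only finitely many $\pi_\infty$ are possible.

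Put $G_N=\prod_{v|N}G(\mathbf Q_v)$ and $K_N=\prod_{v|N}K_v$. Let $e_N$ be the idempotent equal to $V$ on $K_N(N)=K_N\cap K(N)$ and to zero elsewhere. For a positive integer $D$, a *partition of radius $D$* is a finite set $\mathcal C\subset C_c^\infty(G_N)$ of mutually orthogonal self-adjoint idempotents with sum $e_N$, such that

* each $e\in\mathcal C$ is invariant under conjugation by $K_N$;
* if $e(x)\neq0$, then for every $v|N$ the matrix $Dx_v$ is integral and $x_v\in G(\mathbf Q_v)^1$.

Let $d_e(\pi)$ be the rank of $e$ on $\pi_f^{K(N)}$. Then
$$\sum_e d_e(\pi)=\dim\pi_f^{K(N)},\qquad e(1)=\|e\|_2^2,\qquad \sum_e e(1)=V. \tag{2}$$

Let $\mathcal P$ be a set of primes $p\le P$ with $p\nmid N$ and $p\notin\Sigma$, where $P\ge 2$. An *amplifier of degree $R$* is a sum $A=\sum_{p\in\mathcal P}\phi_p$ of self-adjoint spherical Hecke operators such that $\phi_p(1)=0$, $\|\phi_p\|_2\le1$, and $\phi_p$ is supported on those $x\in G(\mathbf Q_p)^1$ for which $p^Rx$ is integral. As functions on $\prod_{p\in\mathcal P}G(\mathbf Q_p)$ the summands have disjoint supports, so $\|A\|_2^2\le|\mathcal P|$. We write $A(\pi)$ for the eigenvalue of $A$ on $\pi$, which is real.

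**Proposition 1.** *Let $\mathcal C$ be a partition of radius $D$. For each $e\in\mathcal C$ let $A_e$ be $0$, the identity, or an amplifier of degree $R$. Then*
$$\sum_{e\in\mathcal C}\sum_{\pi\in\Pi}d_e(\pi)A_e(\pi)^2\ll\sum_{e\in\mathcal C}e(1)\|A_e\|_2^2+V(PD)^{c_1}N^{-1/6},$$
*where $c_1\ge1$ depends only on $R$ and $g$.*

The error term does not involve the number of idempotents. This comes from the following estimate.

**Lemma 1.** *Let $\gamma\in G(\mathbf Q)$ be noncentral. Suppose that a nonzero rational multiple $\gamma_0$ of $\gamma$ is an integer matrix with entries at most $H$ in absolute value. Then*
$$\sum_{e\in\mathcal C}|e(\gamma)|\ll VH^{1/2}N^{-1/6}.$$

**Proof:** Choose complex numbers $\epsilon_e$ of modulus $1$ so that $z=\sum\epsilon_ee$ satisfies $z(\gamma)=\sum|e(\gamma)|$. By orthogonality and (2), $\|z\|_2^2=V$. Let $J$ be the number of cosets $xK_N(N)$ meeting the $K_N$-conjugacy class of $\gamma$. Each has volume $1/V$, and $z$ equals $z(\gamma)$ on each. Hence
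$$z(\gamma)\le VJ^{-1/2}. \tag{3}$$

If $k\gamma k^{-1}\in\gamma K_N(N)$, then $k\gamma_0\equiv\gamma_0k\pmod N$. Thus $J\ge\prod_{v^n\|N}J_v$, where $J_v$ is the index of the centralizer of $\gamma_0$ in $\mathcal G(\mathbf Z/v^n)$. Fix a basis of ${\rm Lie}\,G$ consisting of integer matrices. Since $G$ is connected, some basis element $y$ does not commute with $\gamma_0$. Let $\Delta$ be a nonzero entry of $[\gamma_0,y]$, so that $|\Delta|\ll H$. We claim that
$$J_v\ge v^{n/3}|\Delta|_v. \tag{4}$$

Suppose $n\ge2$ and put $b=\lfloor n/2\rfloor\geq n/3$. The matrices $1+jv^{n-b}y$, with $j\in\mathbf Z$, form a subgroup of $\mathcal G(\mathbf Z/v^n)$. Such a matrix commutes with $\gamma_0$ only if $v^b\mid j\Delta$, which gives (4).

Suppose $n=1$. We may assume $v\nmid\Delta$. The centralizer is then cut out of the geometrically irreducible variety $\mathcal G_{\mathbf F_v}$, of bounded degree, by linear equations which do not all vanish on it. It therefore has $O(v^{\dim G-1})$ points. Since $|\mathcal G(\mathbf F_v)|\ge(v-1)^{\dim G}$, we get $J_v\gg v$, and (4) holds once $\Sigma$ is large enough.

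Hence $J\ge N^{1/3}/|\Delta|$, and the lemma follows from (3). $\Box$

**Proof of Proposition 1:** Choose $f_\infty=u*u^*$, with $u\in C_c^\infty(G(\mathbf R)/\mathbf R_{>0})$, having trace at least $1$ on each possible $\pi_\infty$. Put $f_e=f_\infty\otimes e\otimes(A_e*A_e)$, completed by the characteristic functions of the remaining $K_v$. Its trace on every unitary representation is nonnegative. By the trace formula, the sum to be estimated is at most
$$\int_{[G]}\sum_{\gamma\in G(\mathbf Q)}\sum_{e}f_e(x^{-1}\gamma x)\,dx. \tag{5}$$
For large $\Sigma$ we may take $x\in\Omega\times\prod_{v\notin\Sigma}K_v$, where $\Omega$ is a fixed compact subset of $G(\mathbf R)\times\prod_{v\in\Sigma}G(\mathbf Q_v)$.

Let $Z$ be the center of $G$. A central element of $G(\mathbf Q_v)^1$ lies in every maximal compact subgroup. So a central $\gamma$ contributing to (5) lies in $Z(\mathbf Q)\cap K$. This group is finite, because $Z(\mathbf R)$ is compact modulo scalars, and it is trivial because $K$ is neat. The term $\gamma=1$ is a constant times $\sum e(1)\|A_e\|_2^2$.

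Now let $\gamma$ be a noncentral element which contributes. Its denominator divides $D_0D(pp')^R$, where $D_0$ is fixed and $p,p'\in\mathcal P\cup\{1\}$. Its similitude factor is a unit outside $\Sigma$ and has bounded valuations in $\Sigma$, so it takes finitely many values. Therefore $\gamma$ lies in a fixed compact subset of $G(\mathbf R)$. It follows that there are $O(P^2H^{4g^2})$ such $\gamma$, and that Lemma 1 applies to each, with $H\asymp DP^{2R}$.

Finally, $e(x^{-1}\gamma x)=e(\gamma)$, and $|A_e*A_e|\le\|A_e\|_2^2\le P$ everywhere. So each of these $\gamma$ contributes $O(PVH^{1/2}N^{-1/6})$. $\Box$

## 3. Separation of Bernstein components

We next construct a partition of small radius which almost separates the Bernstein components. Say that an idempotent *meets* a component if it acts nontrivially on some irreducible representation in it.

**Proposition 2.** *There is a constant $c_2$, depending only on $G\subset{\rm GSp}_{2g}$, with the following property. For $0<\varepsilon\le1/10$ there are a partition $\mathcal C$ of radius $D\le N^{c_2\varepsilon}$ and a subset $\mathcal C_0\subset\mathcal C$ such that*

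*(a) each $e\in\mathcal C_0$ meets at most $N^{c_2\varepsilon}$ Bernstein components of $G_N$;*

*(b) $\sum_{e\notin\mathcal C_0}e(1)\ll_\varepsilon VN^{-\eta}$ for some $\eta=\eta(G,\varepsilon)>0$.*

The construction is local. Let $v\notin\Sigma$. In this section $c$ denotes constants depending only on $G\subset{\rm GSp}_{2g}$.

**Lemma 2.** *(a) The irreducible representations of $G(\mathbf Q_v)$ containing a given irreducible representation $\theta$ of $K_v/K_v(1)$ lie in a single Bernstein component.*

*(b) For $n\geq1$, at most $v^{cn}$ components contain a representation with a nonzero $K_v(n)$-fixed vector.*

**Proof:** (a) Let $(\mathcal M(\mathbf F_v),\tau)$ be the cuspidal support of $\theta$. Here $\mathcal M$ is a Levi subgroup of $\mathcal G_{\mathbf Z_v}$, with generic fiber $M$. A representation containing $\theta$ contains the corresponding minimal type of depth zero. By [MP, §6], its supercuspidal support is a representation of $M(\mathbf Q_v)$ compactly induced from an irreducible representation, containing $\tau$, of the normalizer of $\mathcal M(\mathbf Z_v)$.

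By the Cartan decomposition, this normalizer is $\mathcal M(\mathbf Z_v)\times L_M$. Here $L_M$ consists of the $\lambda(v)$ with $\lambda$ a $\mathbf Q_v$-rational central cocharacter of $M$. The supercuspidal support is therefore unique up to unramified twist.

(b) By the Iwasawa decomposition, such a component comes from a standard Levi subgroup $M$ and a supercuspidal representation $\tau$ of $M(\mathbf Q_v)$ having a nonzero vector fixed by $K'=K_v(n)\cap M(\mathbf Q_v)$. After an unramified twist, $\tau$ is a representation of $\overline M=M(\mathbf Q_v)/L_M$, which has compact center. Give $\mathcal M(\mathbf Z_v)$ volume $1$ and let $\deg\tau$ be the formal degree. Schur orthogonality and Bessel's inequality give
$$\sum_\tau\deg\tau\le{\rm vol}(K')^{-1}\le v^{cn}.$$

It remains to bound $\deg\tau$ from below. The Euler–Poincaré formula of Schneider and Stuhler [SS, III.4] reads
$$\deg\tau=\sum_{\mathcal F}(-1)^{\dim\mathcal F}\frac{\dim\tau^{U_{\mathcal F}}}{{\rm vol}(\overline M_{\mathcal F})}.$$
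Here $\mathcal F$ runs over the boundedly many orbits of facets in the reduced building, $\overline M_{\mathcal F}$ is the stabilizer, and $U_{\mathcal F}$ is a suitable compact open subgroup. Each stabilizer contains an Iwahori subgroup with index at most $v^c$, and the volume of an Iwahori subgroup is the reciprocal of an integer. Thus $\deg\tau$ is a positive rational number whose denominator is at most a fixed power of $v$. So $\deg\tau\ge v^{-c}$. $\Box$

For $n\ge2$ we use the Lie algebra $\mathfrak g_v$ of $\mathcal G_{\mathbf Z_v}$. Let $\Phi$ be the set of absolute roots. Let $\mathfrak d$ be the invariant polynomial on ${\rm Lie}\,G$ given on a Cartan subalgebra by
$$\mathfrak d=\prod_{\alpha\ne\beta\in\Phi\cup\{0\}}(\alpha-\beta),$$
and let $t$ be its degree. Enlarging $\Sigma$, we may assume that

* $v>t$, and $\mathfrak d$ is integral on $\mathfrak g_v$ and nonzero modulo $v$;
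* the trace form $\langle\ ,\ \rangle$ is unimodular on $\mathfrak g_v$;
* $\mathfrak g_v$ is the direct sum of its center and its derived algebra, and ${\rm ad}$ is injective on the latter modulo $v$.

Put $b=\lfloor n/2\rfloor$ and $a=\lfloor\varepsilon n\rfloor$, so that $b>2a$. Let $\psi$ be a character of $\mathbf Q_v$ with kernel $\mathbf Z_v$. The characters of the abelian group $K_v(n-b)/K_v(n)$ are
$$\psi_\xi(\exp(v^{n-b}y))=\psi(v^{-b}\langle\xi,y\rangle),\qquad \xi\in\mathfrak g_v/v^b\mathfrak g_v.$$
Let $e_\xi$ be the corresponding idempotents. Call $\xi$ *good* if $|\mathfrak d(\xi)|_v\ge v^{-a}$, and *bad* otherwise.

For a component $\mathfrak s$ let $E_{\mathfrak s}$ be its projector in the Bernstein center. A theorem of Dat [Da] (see also [BKB]) says that the distribution $E_{\mathfrak s}$ is supported on compact elements, that is, on elements lying in compact subgroups.

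**Lemma 3.** *If $\xi$ is good and $(E_{\mathfrak s}*e_\xi)(x)\ne0$, then $x\in G(\mathbf Q_v)^1$ and $v^{ca}x$ is integral.*

**Proof:** The function $E_{\mathfrak s}*e_\xi$ transforms by the same character of $K_v(n-b)$ on both sides. By Dat's theorem we may multiply $x$ by an element of this group and assume that $x$ is compact. This gives the first assertion.

We next use Howe's intertwining argument [Ho]. Nonvanishing at $x$ forces $\psi_\xi(k)=\psi_\xi(x^{-1}kx)$ whenever both sides are defined. Since $\mathfrak g_v$ is self-dual, this says that
$$\xi-{\rm Ad}(x)\xi\in v^b\big(\mathfrak g_v+{\rm Ad}(x)\mathfrak g_v\big).$$
So there are $\xi_1,\xi_2\equiv\xi\pmod{v^b}$ with ${\rm Ad}(x)\xi_1=\xi_2$. They are good, hence regular semisimple.

Pass to a finite extension of $\mathbf Q_v$ containing the common eigenvalues $t_\alpha$, $\alpha\in\Phi\cup\{0\}$, of ${\rm ad}\,\xi_1$ and ${\rm ad}\,\xi_2$. Let $\|\ \|$ be the norm defined by $\mathfrak g_v$. The eigenprojectors
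$$p_{\alpha,i}=\prod_{\beta\ne\alpha}\frac{{\rm ad}\,\xi_i-t_\beta}{t_\alpha-t_\beta}$$
satisfy $\|p_{\alpha,i}\|\le v^a$ and $\|p_{\alpha,1}-p_{\alpha,2}\|\le v^{a-b}$. Define a second norm by $\|y\|'=\max_\alpha\|p_{\alpha,1}y\|$, so that
$$\|y\|\le\|y\|'\le v^a\|y\|.$$

Put $T=\sum_\alpha p_{\alpha,2}p_{\alpha,1}$. Then $T-1=\sum_\alpha(p_{\alpha,2}-p_{\alpha,1})p_{\alpha,1}$ has operator norm at most $v^{2a-b}<1$ for either norm. In particular $T$ is an isometry for both. The operator $B=T^{-1}{\rm Ad}(x)$ preserves each eigenspace of ${\rm ad}\,\xi_1$, so it acts by a scalar on each root line.

If $y$ centralizes $\xi_1$, then ${\rm ad}({\rm Ad}(x)y)=\sum_\alpha\alpha(y)p_{\alpha,2}$, and ${\rm Ad}(x)y$ has the same central part as $y$. Hence $\|By\|\le v^a\|y\|$ for such $y$.

Let $z$ be a scalar of largest absolute value among those on the root lines, and suppose that $|z|>v^a$. Then $z^{-1}B$ preserves the unit ball of $\|\ \|'$, and its reduction has the eigenvalue $1$. The operator $z^{-1}{\rm Ad}(x)=Tz^{-1}B$ has the same reduction. So ${\rm Ad}(x)$ has an eigenvalue of absolute value $|z|>1$, which is impossible for compact $x$.

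It follows that $\|{\rm Ad}(x)\|'\le v^a$, and so $\|{\rm Ad}(x)\|\le v^{2a}$. Write $x\in K_v\lambda(v)K_v$. Then $|\langle\alpha,\lambda\rangle|\le2a$ for all roots $\alpha$. Also $\lambda$ is a cocharacter of the derived group, because $x\in G(\mathbf Q_v)^1$. Hence $v^{ca}x$ is integral. $\Box$

**Proof of Proposition 2:** Let $v^n\|N$. If $n=1$, take the primitive central idempotents of $\mathbf C[K_v/K_v(1)]$. Each meets one component, by Lemma 2(a).

If $n\ge2$, let $e^{\rm good}$ and $e^{\rm bad}$ be the sums of the $e_\xi$ over good and bad $\xi$. Take $e^{\rm bad}$ together with the nonzero functions $E_{\mathfrak s}*e^{\rm good}$. These are orthogonal self-adjoint idempotents, invariant under conjugation by $K_v$, whose sum is the idempotent of $K_v(n)$. The first meets at most $v^{cn}$ components, by Lemma 2(b). Each of the others meets one.

Let $\mathcal C$ consist of all tensor products of these local idempotents. By Lemma 3 it is a partition of radius at most $N^{c\varepsilon}$. For $e\in\mathcal C$, let $m(e)$ be the product of the $v^n\|N$ at which the local factor of $e$ is $e^{\rm bad}$. Define $\mathcal C_0$ by the condition $m(e)\le N^\varepsilon$. Then (a) holds.

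For (b), a linear change of coordinates over $\mathbf Z_v$ makes $\mathfrak d$ a unit times a monic polynomial of degree $t$ in the first coordinate. Fix the other coordinates. The set where $|\mathfrak d|_v\le v^{-a-1}$ then lies in $t$ discs of radius $v^{-(a+1)/t}$. So the proportion of bad $\xi$ is at most $tv^{-\varepsilon n/t}$, and
$$\sum_{m(e)=m}e(1)\le Vt^{\omega(m)}m^{-\varepsilon/t},$$
where $\omega(m)$ is the number of prime factors of $m$. Summing over the unitary divisors $m>N^\varepsilon$ of $N$ gives at most
$$V(1+t)^{\omega(N)}N^{-\varepsilon^2/t}\ll_\varepsilon VN^{-\varepsilon^2/2t}.\qquad\Box$$

## 4. Consequences of local-global compatibility

Fix an isomorphism $\overline{\mathbf Q}_\ell\cong\mathbf C$. Fix also a finite Galois extension $F/\mathbf Q$ which contains $E$ and splits $G$, and include its ramified primes in $\Sigma$. Matsushima's formula gives a decomposition
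$$H^*(S_{N,\overline{\mathbf Q}},\overline{\mathbf Q}_\ell)=\bigoplus_{\pi_f}\pi_f^{K(N)}\otimes U(\pi_f), \tag{6}$$
with ${\rm Gal}(\overline{\mathbf Q}/F)$ acting on the second factors. The dimension of $U(\pi_f)$ is at most a constant times the number of $\pi\in\Pi$ with finite part $\pi_f$.

Let $\Lambda$ be the cocharacter lattice of a split maximal torus of $G_F$, let $\Lambda_0$ be the coroot lattice, and let $W$ be the Weyl group. Let $r$ be the minuscule representation of the dual group attached to $X$, and put $\kappa=\dim r$. Its weights form a single $W$-orbit $\mathcal W\subset\Lambda$ of noncentral cocharacters. Depending on conventions, this is the orbit of the Hodge cocharacter or of its inverse. The choice will not matter.

Fargues and Scholze attach a semisimple parameter $\varphi_{\pi_v}$ to each irreducible representation $\pi_v$ of $G(\mathbf Q_v)$. It agrees with class field theory for tori, and is compatible with twisting and parabolic induction [FS, Theorem I.9.6]. Hence it is given by the Satake parameter when $\pi_v$ is unramified, and its restriction to inertia depends only on the Bernstein component of $\pi_v$. We use the compatibility theorem of [DHKZ], which holds for Hodge type with arbitrary level at $v$, in the following form.

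**(LG)** *Let $v\notin\Sigma$ and let $w|v$ be a place of $F$. Every irreducible subquotient of $U(\pi_f)$ under the Weil group of $F_w$ is a subquotient of $(r\circ\varphi_{\pi_v})\otimes|\cdot|^{-d/2}$.*

The second theorem we quote is proved in [CT], and with a wider half-plane in [Li].

**(Z)** *For every number field $L$, the function $\zeta_L(s)$ has no zero with ${\rm Re}\,s>31/32$.*

From now on $\mathcal P$ is the set of all primes $p\le P$ which split completely in $F$, with $p\nmid N$ and $p\notin\Sigma$. Choose a prime $\mathfrak p$ of $F$ above each of them. This identifies the spherical Hecke algebra at $p$ with $\mathbf C[\Lambda]^W$, and gives $\pi$ a Satake parameter $s_p\in{\rm Hom}(\Lambda,\mathbf C^\times)/W$. We write $[\lambda]$ for the function $s\mapsto s(\lambda)$. By (LG), every eigenvalue of the geometric Frobenius ${\rm Fr}_{\mathfrak p}$ on $U(\pi_f)$ has the form
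$$p^{d/2}s_p(\lambda),\qquad\lambda\in\mathcal W. \tag{7}$$

Let $\Pi_1$ consist of the $\pi\in\Pi$ for which $U(\pi_f)$ has a constituent of dimension one. Let $\Pi_2$ consist of those for which it has a potentially abelian constituent of dimension at least two.

**Proposition 3.** *There is a finite dimensional space $\mathcal V\subset\mathbf C[\Lambda_0]^W$, depending only on $(G,X)$, with the following properties.*

*(a) For every $\varepsilon>0$ and every Bernstein component $\mathfrak s$ of $G_N$, there is a list of $O_\varepsilon(N^\varepsilon)$ sequences $(Q_p)_{p\in\mathcal P}$ of nonzero elements of $\mathcal V$ such that, if $\pi\in\Pi_1$ and $\bigotimes_{v|N}\pi_v$ lies in $\mathfrak s$, then one of these sequences satisfies $Q_p(s_p)=0$ for all $p\in\mathcal P$.*

*(b) There is a fixed nonzero $Q_0\in\mathcal V$ such that, if $P=N^\beta$ with $\beta>0$ fixed and $N$ is large, then every $\pi\in\Pi_2$ satisfies $Q_0(s_p)=0$ for at least a quarter of the $p\in\mathcal P$.*

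We first control the ramification above $\Sigma$.

**Lemma 4.** *Let $w$ be a place of $F$ above $v\in\Sigma$. The restrictions to the inertia group $I_w$ of the one-dimensional constituents of (6) lie in a finite set independent of $N$.*

**Proof:** Since $G^{\rm ad}$ is anisotropic, $S_1$ has a proper flat model over the integers of $F_w$ to which its abelian scheme extends [Ma]. It is obtained by normalizing a Siegel moduli scheme of level prime to $v$ in $S_1$. By de Jong's theorem [dJ], after a finite extension of $F_w$ each component of this model is dominated by a generically finite, projective, strictly semistable scheme.

As $v\nmid N$, adding a level $N$ structure gives a finite étale cover of that scheme, which is again semistable. The cohomology of $S_N$ injects into the cohomology of the generic fibers of these covers. Hence there is a finite extension $F'/F_w$, independent of $N$, over which (6) has unipotent inertia if $v\ne\ell$, and is semistable if $v=\ell$ [Ts].

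In the first case a one-dimensional constituent is trivial on the inertia group of $F'$. In the second it is crystalline over $F'$ with bounded Hodge–Tate weights, and these weights determine it on the inertia group of $F'$. That group has finite index in $I_w$, so the lemma follows. $\Box$

**Proof of Proposition 3:** (a) Let $\chi$ be a one-dimensional constituent of $U(\pi_f)$. By (LG), it is unramified at the places not above $N$ or $\Sigma$. At a place above $N$, the component $\mathfrak s$ leaves at most $\kappa$ possibilities for its restriction to inertia. Lemma 4 deals with the places above $\Sigma$. Two characters agreeing on all inertia groups differ by a character of the narrow class group of $F$. So, given $\mathfrak s$, the number of possibilities for $\chi$ is
$$O\big(\kappa^{[F:\mathbf Q]\omega(N)}\big)=O_\varepsilon(N^\varepsilon).$$

Let $\omega_\pi$ be the restriction of the central character of $\pi$ to $Z^0(\mathbf A)$. It is trivial on $Z^0(\mathbf Q)$, on the identity component of $Z^0(\mathbf R)$, and on $Z^0(\mathbf Q_v)\cap K_v$ for $v\nmid N$. For $v|N$ its restriction to the last group is determined by $\mathfrak s$. The torus $Z^0$ has finite class number, so there are $O(1)$ possibilities for $\omega_\pi$.

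Choose an even $h>0$ and a central cocharacter $\nu$ such that $\lambda_0=h\lambda-\nu$ lies in $\Lambda_0$ for all $\lambda\in\mathcal W$. Each $\lambda_0$ is nonzero, since $\lambda$ is noncentral. We have $s_p(\nu)=\omega_\pi(\nu(p))$. By (7), the polynomial
$$Q_p=\prod_{\lambda\in\mathcal W}\big([\lambda_0]-z_p\big),\qquad z_p=\frac{\big(p^{-d/2}\chi({\rm Fr}_{\mathfrak p})\big)^h}{\omega_\pi(\nu(p))},$$
vanishes at $s_p$. It is nonzero and $W$-invariant, it lies in a fixed finite dimensional space, and it depends only on $\chi$, $\omega_\pi$ and $\mathfrak p$. This proves (a).

(b) Let $\sigma$ be a potentially abelian constituent of dimension at least two, with image $\Gamma$. Formula (7) holds at all primes of $F$ of degree one, with finitely many exceptions. So, by Chebotarev's theorem, every element of $\Gamma$ has at most $\kappa$ distinct eigenvalues. Put $m=(13^\kappa)!$. We claim that $\Gamma$ has a proper open normal subgroup $\Gamma'$ such that

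(i) $\Gamma/\Gamma'$ has exponent dividing $m$;

(ii) every element outside $\Gamma'$ has two distinct eigenvalues with the same $m$-th power.

Suppose first that $\sigma$ is imprimitive, and let $\Gamma'$ be the kernel of the action on a system of blocks. An element having a cycle of length $j$ on the blocks has all the $j$-th roots of some nonzero number among its eigenvalues. Thus $j\le\kappa$, and (i) and (ii) follow.

Suppose now that $\sigma$ is primitive. By Clifford's theorem every abelian normal subgroup is scalar, so the projective image of $\Gamma$ is finite. Let $\Gamma'$ be the subgroup of scalars. Lift $\Gamma/\Gamma'$ to a finite primitive group $\widetilde\Gamma$ of unitary matrices.

We use the lemma of Frobenius from the classical proof of Jordan's theorem (see [Is, Chapter 14]): in a finite unitary group, any two elements at distance less than $1/2$ from $1$ in operator norm commute. Such elements of $\widetilde\Gamma$ generate an abelian normal subgroup, so they are scalars. By Dirichlet's box principle, each $x\in\widetilde\Gamma$ has a power $x^j$, with $1\le j\le13^\kappa$, whose eigenvalues are all within $2\pi/13<1/2$ of $1$. So $x^m$ is scalar, which gives (i) and (ii).

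Now enlarge $\Gamma'$ to a maximal proper normal subgroup. By the classification of finite simple groups, only finitely many of them have exponent dividing $m$. So $\Gamma'$ cuts out a Galois extension $L\ne F$ of $F$ of bounded degree. It is unramified outside $N$ and $\Sigma$, whence $\log|{\rm disc}\,L|\ll\log 2N$. By (Z) and the explicit formula, the number of primes of $L$ of norm at most $P=N^\beta$ is
$${\rm Li}(P)+O\big(P^{31/32}\log^2(NP)\big)=(1+o(1))\frac P{\log P},$$
uniformly in $L$.

A prime $p\in\mathcal P$ which splits completely in $L$ lies below at least $2[F:\mathbf Q]$ of these. On the other hand $|\mathcal P|\sim P/([F:\mathbf Q]\log P)$. So at least $(\frac12-o(1))|\mathcal P|$ primes $p\in\mathcal P$ lie below a prime of $F$ whose Frobenius is nontrivial in ${\rm Gal}(L/F)$.

For such $p$, apply (ii) and (7) at that prime of $F$. They show that $s_p$ takes the value $1$ on the image of some $m(\lambda-\lambda')$, with $\lambda\ne\lambda'$ in $\mathcal W$, under an automorphism of the root datum. The automorphism accounts for the change of prime above $p$, and it preserves the Killing form on $\Lambda_0$. We may therefore take
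$$Q_0=\prod_{\mu}([\mu]-1),$$
where $\mu$ runs over the nonzero elements of $\Lambda_0$ in a sufficiently large fixed ball for the Killing form. $\Box$

**Remark:** In (a) the total number of characters $\chi$ can be a power of $N$ much larger than the saving which an amplifier provides. This is the reason for §3.

## 5. Counting representations and cycles

The relations of Proposition 3 can now be inserted into Proposition 1.

**Proposition 4.** *For some $\delta>0$ depending only on $(G,X)$,*
$$\sum_{\pi\in\Pi_1\cup\Pi_2}\dim\pi_f^{K(N)}\ll VN^{-\delta}.$$

For $\pi\in\Pi_2$ the relation holds at a set of primes depending on $\pi$, and we do not assume that $\pi$ is tempered. The amplifier must therefore be bounded below on the whole unitary dual.

**Lemma 5.** *There is $R$, depending only on $\mathcal V$ and $G\subset{\rm GSp}_{2g}$, with the following property. For any nonzero $Q_p\in\mathcal V$, $p\in\mathcal P$, there is an amplifier $A$ of degree $R$ such that for all $\pi\in\Pi$*
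$$A(\pi)\ge\#\{p\in\mathcal P:Q_p(s_p)=0\}-\tfrac1{10}|\mathcal P|.$$

**Proof:** Normalize each nonzero $Q\in\mathcal V$ to have maximum modulus $1$ on the compact torus ${\rm Hom}(\Lambda,S^1)$. Let $Q^*$ be its adjoint in the Hecke algebra, and put
$$Q_{(j)}=(1-QQ^*)^{2j}.$$
On a unitary spherical representation this acts by $(1-|Q(s_p)|^2)^{2j}$. That number is nonnegative, and equals $1$ if $Q(s_p)=0$.

On the compact torus $0\le Q_{(j)}\le1$, and $Q_{(j)}$ decreases to $0$ almost everywhere as $j\to\infty$. The normalized $Q$ form a compact set. By Dini's theorem, the Haar integral of $Q_{(j)}$ tends to $0$ uniformly in $Q$. By Macdonald's formula [Mac], the spherical Plancherel measure $\mu_p$ is a probability measure whose density is bounded independently of $p$. So we can fix $j$ such that
$$\int Q_{(j)}\,d\mu_p\le\frac1{10}$$
for all $p$ and all normalized $Q$.

Let $\phi_p$ be the Hecke operator with Satake transform $(Q_p)_{(j)}-\int(Q_p)_{(j)}d\mu_p$. Plancherel's formula gives $\phi_p(1)=0$ and $\|\phi_p\|_2\le1$. Moreover $\phi_p$ is supported on double cosets $K_p\lambda(p)K_p$ with $\lambda$ in a fixed finite subset of $\Lambda_0$. Hence $A=\sum\phi_p$ has the required properties. $\Box$

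**Proof of Proposition 4:** Take $R$ from Lemma 5 and then $c_1$ from Proposition 1. Put
$$\beta=\frac1{24c_1},\qquad P=N^\beta,\qquad\varepsilon=\frac{\beta}{4(c_2+1)},$$
and let $\mathcal C_0\subset\mathcal C$ be given by Proposition 2. Then $D\le P$, so the last term in Proposition 1 is at most $VN^{-1/12}$. We may assume that $N$ is large.

First take $A_e$ to be the identity for $e\notin\mathcal C_0$ and $0$ otherwise. Propositions 1 and 2(b) give
$$\sum_{e\notin\mathcal C_0}\sum_{\pi\in\Pi}d_e(\pi)\ll V(N^{-\eta}+N^{-1/12}). \tag{8}$$

For $e\in\mathcal C_0$, combine the lists of Proposition 3(a) for the components which $e$ meets, and add the constant sequence $Q_0$. Repeating entries if necessary, we may assume that all the resulting lists have the same length $M$, where
$$M\ll N^{(c_2+1)\varepsilon}=N^{\beta/4}.$$
Let $A_{e,1},\dots,A_{e,M}$ be the amplifiers which Lemma 5 attaches to them.

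If $\pi\in\Pi_1\cup\Pi_2$ and $d_e(\pi)>0$, then by Proposition 3 we have $A_{e,j}(\pi)\ge(\frac14-\frac1{10})|\mathcal P|$ for at least one $j$. Apply Proposition 1 once for each $j$, with $A_e=0$ outside $\mathcal C_0$. Using (2) and $|\mathcal P|\gg P/\log P$, we get
$$\sum_{e\in\mathcal C_0}\ \sum_{\pi\in\Pi_1\cup\Pi_2}d_e(\pi)\ll\frac{M}{|\mathcal P|^2}\big(V|\mathcal P|+VN^{-1/12}\big)\ll VN^{-\beta/2}. \tag{9}$$
By (2), adding (8) and (9) proves the proposition with $\delta=\min(\eta,\beta/2)$. $\Box$

Theorem 2 follows from Proposition 4 and (6), since the restriction to $F$ of a potentially abelian constituent over $E$ is a sum of potentially abelian constituents.

For Theorem 1, the Tate classes form a finite dimensional Galois-stable space on which an open subgroup acts trivially. After undoing the Tate twist, all its constituents are potentially abelian, so Theorem 2 bounds its dimension. Every cycle over $\mathbf C$ is homologous to one over $\overline{\mathbf Q}$, whose class is a Tate class.

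For the Corollary, let $Y$ have degree $n$ over its image in $S_1(\mathbf C)$, so that ${\rm vol}(Y)\asymp n$. The group $K/K(N)$ permutes transitively the $V/n$ components above this image, so they are all isomorphic to $Y$. By Theorem 1, the algebraic cycles on $Y$ span a space of dimension $O(nN^{-\delta})$. Since $n\le V\le N^{4g^2}$, we may take $\delta'=\delta/4g^2$.
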